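# Krylov–Safonov theory for singular jump measures: a theorem and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an $L^p$ Aleksandrov–Bakelman–Pucci (ABP) estimate, a weak Harnack inequality and a Hölder estimate for all uniformly elliptic symmetric stable operators with measurable coefficients. The jump measures may be purely singular, and the constants are uniform as the order tends to 2. The theorem also covers kernels of variable order and Lévy-driven stochastic equations with measurable matrix coefficients. We then show that ellipticity alone does not suffice: in every dimension and for every order in $(0,2)$, the Hölder estimate fails for general uniformly elliptic jump measures. This answers an open question recorded by Fernández-Real and Ros-Oton.

## 1. Introduction

Write $\delta_yu(x)=\frac12\big(u(x+y)+u(x-y)\big)-u(x)$, and consider the equation

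$$\int_{\mathbb R^n}\delta_yu(x)\,\mu_x(dy)=f(x)\quad\text{in }B_1.\tag{1.1}$$

The $\mu_x$ are symmetric Lévy measures with no regularity in $x$. The natural ellipticity condition of order $\sigma\in(0,2)$ is

$$\Lambda^{-1}r^{2-\sigma}\le\int_{B_{2r}\setminus B_r}(e\cdot y)^2\,\mu_x(dy)\le\Lambda r^{2-\sigma}\qquad(r>0,\ |e|=1).\tag{1.2}$$

Does (1.2) imply an interior Hölder estimate, as uniform ellipticity does in the Krylov–Safonov theorem? This is the first problem on the list [W]. With a slightly weaker lower bound, it is Open question 3.4 in [FR1].

### Previous results

- For kernels pointwise comparable to $|y|^{-n-\sigma}$, Hölder estimates are due to Bass–Levin [BL] and Silvestre [S]. Caffarelli–Silvestre [CS] made them uniform as $\sigma\to2$. Kim–Lee [KL] extended this to kernels comparable to $|y|^{-n}\varphi(|y|)^{-1}$.
- The best general result, according to [FR1], is that of Schwab–Silvestre [SS]. It needs a density bounded below by $c|y|^{-n-\sigma}$ on a fixed proportion of each annulus, so it excludes singular measures.
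- For singular measures, Bass–Chen [BC] treated $dX=A(X_-)\,dZ$ with cylindrical stable $Z$ and *continuous* $A$. Fernández-Real–Ros-Oton [FR2] treated general measures with *small oscillation* in $x$.
- Integral ABP estimates are known for kernels $(y^TA(x)y)|y|^{-n-\sigma-2}$, by Guillen–Schwab [GS] and Kitano [K]. Jiang–Xu [JX] showed that every $L^p$ ABP estimate with $p<\infty$ fails in the class of [CS].

To my knowledge, the Hölder estimate was open even for $\sum_i a_i(x)(-\partial_i^2)^{\sigma/2}$ with measurable $1\le a_i\le\Lambda$.

### The positive results

Let $\pi\neq0$ be a symmetric Lévy measure on $\mathbb R^d\setminus\{0\}$, and set

$$h(r)=\int\min(1,|z|^2/r^2)\,\pi(dz).$$

Let $\mathbb A$ be the set of $n\times d$ matrices of operator norm at most 1. For $A\in\mathbb A$ and a probability measure $\nu$ on $\mathbb A$, put

$$L_Au(x)=\int\delta_{Az}u(x)\,\pi(dz),\qquad L_\nu=\int L_A\,\nu(dA).$$

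Fix $\lambda\in(0,1]$. Let $\mathcal N$ be the set of all $\nu$ such that

$$\int_{\mathbb A}\int_{|z|\le r}(e\cdot Az)^2\,\pi(dz)\,\nu(dA)\ge\lambda r^2h(r)\qquad(0<r\le1,\ |e|=1).\tag{E}$$

This set is convex and weakly compact, and we assume that it is nonempty. Define

$$\mathcal M^+u=\sup_{\nu\in\mathcal N}L_\nu u,\qquad \mathcal M^-u=\inf_{\nu\in\mathcal N}L_\nu u.$$

Inequalities for these operators are understood in the viscosity sense (Section 2).

**Theorem 1.** *There are $p,C<\infty$ and $\alpha,\varepsilon_0>0$, depending only on $n,d,\lambda$, with the following properties. Let $0<R\le1$ and $C_0\ge0$. Let $u$ be bounded and Borel on $\mathbb R^n$, and continuous on $\overline{B}_R$.*

*(a) (ABP estimate.) If $0\le f\in C(\overline B_R)$, $\mathcal M^+u\ge-f$ in $B_R$, and $u\le0$ outside $B_R$, then*

$$\sup u\le\frac C{h(R)}\Big(R^{-n}\int_{B_R\cap\{u>0\}}f^p\Big)^{1/p}.$$

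*(b) (Weak Harnack inequality.) If $u\ge0$ in $\mathbb R^n$ and $\mathcal M^-u\le C_0$ in $B_R$, then for all $\tau>0$,*

$$|\{u>\tau\}\cap B_{R/2}|\le CR^n\tau^{-\varepsilon_0}\Big(\inf_{B_{R/2}}u+\frac{C_0}{h(R)}\Big)^{\varepsilon_0}.$$

*(c) (Hölder estimate.) If $\mathcal M^+u\ge-C_0$ and $\mathcal M^-u\le C_0$ in $B_R$, then*

$$R^\alpha[u]_{C^\alpha(B_{R/2})}\le C\Big(\sup_{\mathbb R^n}|u|+\frac{C_0}{h(R)}\Big).$$

The theorem applies to $L_{\nu_x}u=f$ with arbitrary $\nu_x\in\mathcal N$, and to Bellman and Isaacs equations built from these operators. The full Harnack inequality fails in this class even for constant coefficients [BC].

**Main example.** Suppose that $\int_0^1 z\,dz/\varphi(z)<\infty$ and that $\varphi(R)/\varphi(r)\ge a^{-1}(R/r)^{\sigma_0}$ for $r\le R$, with $\sigma_0>0$. This includes every $\varphi$ in [KL]. Consider

$$\int_{S^{n-1}}\int_{\mathbb R}\delta_{z\theta}u(x)\,\frac{dz}{|z|\varphi(|z|)}\,\varsigma_x(d\theta),$$

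where the $\varsigma_x$ are arbitrary measures satisfying

$$\varsigma_x(S^{n-1})\le\Lambda_0,\qquad \inf_{|e|=1}\int(e\cdot\theta)^2\,\varsigma_x(d\theta)\ge\lambda_0 .$$

Take $d=1$, and let $\nu_x$ be $\varsigma_x/\Lambda_0$ with the missing mass placed at $A=0$. We have

$$\int_0^r\frac{z\,dz}{\varphi(z)}\ge\frac{r^2}{2a\varphi(r)},\qquad\int_r^\infty\frac{dz}{z\varphi(z)}\le\frac a{\sigma_0\varphi(r)}.$$

Hence (E) holds with $\lambda=\lambda_0\Lambda_0^{-1}(1+2a^2/\sigma_0)^{-1}$. The choice $\varphi(r)=r^\sigma/(2-\sigma)$ gives **all uniformly elliptic symmetric stable operators**, with $h(R)=4R^{-\sigma}/\sigma$. The constants are uniform for $\sigma\in[\sigma_0,2)$.

The same proof gives Krylov's estimate for pure jump noise.

**Theorem 2.** *Assume $h(1)=1$. Let $Z$ be a Lévy process, with respect to a given filtration, with exponent $\int(1-\cos\xi\cdot z)\,\pi(dz)$. Let $A_s\in\mathbb A$ be predictable, with the point mass at $A_s$ in $\mathcal N$. Then $X_s=X_0+\int_0^sA\,dZ$ satisfies*

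$$\mathbb E\int_0^1|f(s,X_s)|\,ds\le C\|f\|_{L^p((0,1)\times\mathbb R^n)}$$

*for all Borel $f$, where $p$ and $C$ depend only on $n,d,\lambda$.*

After normalization, this covers any nondegenerate symmetric stable $Z$ in $\mathbb R^n$ with $A_s$ and $A_s^{-1}$ bounded.

### The counterexample

In Theorem 1, one coefficient $\nu_x$ governs the jumps of all sizes. If each scale has its own coefficient, the Hölder estimate can fail.

**Theorem 3.** *Let $n\ge1$ and $\sigma\in(0,2)$. There are a symmetric measure $\mu$ satisfying (1.2), a constant $\Lambda_1$, and, for all large $N$,*

- *coefficients $1\le a_N(x,y)=a_N(x,-y)\le\Lambda_1$, smooth in $x\in B_1$,*
- *functions $u_N\in C_b^\infty(\mathbb R^n)$ with $|u_N|\le2$,*

*such that*

$$\int\delta_yu_N(x)\,a_N(x,y)\,\mu(dy)=0\ \text{ in }B_1,\qquad \operatorname*{osc}_{B_{r_N}}u_N\ge1,\qquad r_N\to0 .$$

So (1.2) implies no a priori modulus of continuity, and the question in [W] and [FR1] has a negative answer.

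### Method

We prove that nonnegative solutions of the adjoint equation lie in $L^q$ for some $q>1$. For second-order equations this viewpoint goes back to Fabes–Stroock [FS]. The structure theorem of De Philippis–Rindler [DR] suggests that it does not require convex envelopes.

Hao–Zhang [HZ] recently obtained such a bound for kinetic diffusions. They control the variation of smoothed coefficients over all scales by a convex functional and take $q$ close to 1. Lemma 5 and our final absorption follow the same principle.

For singular jump measures there are two further difficulties. The coefficient is a measure, and long jumps from many points can focus on a small set. We handle them with an inequality for a weighted Fisher information, combined with a chaining argument in the matrix $A$ (Lemma 7).

The counterexample uses a separate coefficient at each scale to concentrate the invariant measure, as [JX] does. Its new ingredient is a concentration strong enough to produce two interlaced metastable phases.

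## 2. Preliminaries

In Sections 2–4, the constants $c,C>0$ depend only on $n,d,\lambda$.

We say that $\mathcal M^+u\ge-f$ in $\Omega$ if $\mathcal M^+\phi(x)\ge-f(x)$ whenever $\phi$ is bounded, Borel and $C^2$ near $x\in\Omega$, and $u-\phi$ has a global maximum at $x$. Supersolutions are defined symmetrically. Classical solutions and viscosity solutions in the sense of [CS] have this property.

By (E), for almost every $r\le1$,

$$-rh'(r)=2r^{-2}\int_{|z|\le r}|z|^2\,d\pi\ge2\lambda h(r).$$

Since $h$ is locally Lipschitz, it follows that

$$h(\rho)\le(r/\rho)^{2\lambda}h(r)\qquad(0<r\le\rho\le1).\tag{2.1}$$

As $\pi(|z|>\rho)\le h(\rho)$, the layer-cake formula gives

$$\int_{|z|>r}\Big(\frac{\min(1,|z|)}r\Big)^\lambda\pi(dz)\le2h(r)\qquad(0<r\le1).\tag{2.2}$$

For $R\le 1$, replacing $\pi$ by the image of $\pi/h(R)$ under $z\mapsto z/R$ preserves (E). It therefore suffices to prove Theorem 1 with $R=1$ and $h(1)=1$. We assume $h(1)=1$ from now on.

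## 3. The density estimate

Let $\mathbb T=\mathbb R/\mathbb Z$.

**Proposition 4.** *There is $q=q(n,d,\lambda)>1$ with the following property. Let $\Gamma$ be a probability measure on $\mathbb T\times\mathbb T^n\times\mathcal N$ such that*

$$\Big|\int(\partial_s\phi+L_\nu\phi)(s,x)\,d\Gamma(s,x,\nu)\Big|\le2\|\phi\|_\infty\qquad\text{for all }\phi\in C^\infty(\mathbb T^{1+n}).\tag{3.1}$$

*Then the $(s,x)$-marginal of $\Gamma$ has a density whose $L^q$ norm is at most $C$.*

### 3.1. Reduction and notation

Let $\eta$ be a smooth, strictly positive probability density on $\mathbb T^{1+n}$, and let $m$ be its convolution with the marginal of $\Gamma$. It suffices to bound $\|m\|_q$ independently of $\eta$.

Partition $\mathbb A$ into finitely many Borel sets $E_i$ of small diameter, and pick $A_i\in E_i$. Let $F_i$ be the convolution of $\eta$ with the $(s,x)$-marginal of $\nu(E_i)\,d\Gamma$. Discard those $F_i$ that vanish identically. The others are smooth and positive, and $m=\sum_iF_i$.

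If the partition is fine enough, then

$$\sum_iF_i\int_{|z|\le r}(e\cdot A_iz)^2\,d\pi\ge\frac\lambda4r^2h(r)\,m\qquad(0<r\le1,\ |e|=1),\tag{3.2}$$

$$\partial_sm=\int_{|z|\le1}D_z\,\pi(dz)+f,\qquad D_z:=\sum_i\delta_{A_iz}F_i,\qquad\|f\|_{L^1}\le5.\tag{3.3}$$

For (3.2), use $(e\cdot A_iz)^2\ge\frac12(e\cdot Az)^2-\|A-A_i\|^2|z|^2$. In (3.3), the hypothesis (3.1) contributes at most 2 to $\|f\|_1$, and the jumps with $|z|>1$ contribute at most 2. Replacing $A$ by $A_i$ contributes at most 1, because $A\mapsto L_A\eta\in L^1$ is uniformly continuous.

The function $\bar m(s)=\int m(s,x)\,dx$ has mean 1 and derivative $\int f\,dx$. Hence $\bar m\le6$.

Extend $F_i$, $m$ and $f$ to harmonic functions of $(x,t)\in\mathbb T^n\times(0,\infty)$ by the Poisson kernel. Both (3.2) and (3.3) hold at every height $t$. Write $\nabla=\nabla_x$. The formula for the Poisson kernel shows that each positive extension $F$ satisfies

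$$F(x+y,t)\le\Big(1+\frac{|y|}t\Big)^{n+1}F(x,t),\qquad\partial_tF\le\frac Ft,\qquad|\nabla F|\le\frac{CF}t.\tag{3.4}$$

Also $m\le Ct^{-n}$ for $t\le1$.

For $j\ge0$, let $\mathcal D_j$ be the family of half-open dyadic cubes of side $2^{-j}$ in $\mathbb R^{n\times d}$ that contain some $A_i$. Then $\log\#\mathcal D_j\le C(1+j)$. For each such cube $Q$, let $A_Q$ be one of the $A_i$ in $Q$, and put

$$F_Q=\sum_{A_i\in Q}F_i,\qquad\nu_Q=F_Q/m,\qquad\xi_Q=\nabla\log\nu_Q.$$

Let $0<\beta\le\lambda/(2n+2)$, to be chosen at the end. No constant below depends on $\beta$. Set

$$q=1+\beta,\qquad\kappa=1-\beta,\qquad W=m^\beta,\qquad S=\nabla\log m.$$

In this section an unmarked integral is over $(s,x)\in\mathbb T^{1+n}$ at fixed $t$. Define the following functions of $t$:

$$J=\int m^q|S|^2,\qquad P=\int m^{q-2}(\partial_tm)^2,\qquad K=\int m^q|\nabla S|^2,$$

$$I_j=\sum_{Q\in\mathcal D_j}\int WF_Q|\xi_Q|^2,\qquad I=\sum_{j\ge0}2^{-j\lambda/2}I_j.$$

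Since $\sum_QF_Q\xi_Q=0$, we have

$$\sum_{Q\in\mathcal D_j}\int W\frac{|\nabla F_Q|^2}{F_Q}=J+I_j.\tag{3.5}$$

For $X(t)\ge0$, write

$$[X]=\int_0^\infty tX(t)\,dt,\qquad X^*(t)=X(t)+\frac1t\int_{t/2}^{3t/2}X(\tau)\,d\tau.$$

Then $[X^*]\le3[X]$. Put $\mathcal J=[J+P]$. This is finite, because $m$ is smooth and positive and its $(x,t)$-derivatives decay exponentially in $t$.

Finally, let

$$G_Q(x,t)=\sup_{|y|\le t/4}\sum_{l=1}^4t^{l-1}|\nabla^lF_Q(x+y,t)|,$$

and define $G$ in the same way from $m$. By interior estimates for harmonic functions, $G_Q^2$ is at most $C$ times the mean of $|\nabla F_Q|^2$ over the ball of radius $t/2$ about $(x,t)$. On that ball, $F_Q$ and $W$ are comparable to their values at the centre, by Harnack's inequality. Hence

$$\sum_{Q\in\mathcal D_j}\int W\frac{G_Q^2}{F_Q}\le C(J+I_j)^*,\qquad\int W\frac{G^2}m\le CJ^*.\tag{3.6}$$

### 3.2. Two estimates that do not use ellipticity

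**Lemma 5.** *We have $\int m^q\big|_{t=0}\le C+2\beta\mathcal J$ and $[I]\le C(1+\beta\mathcal J)$.*

*Proof.* Let $\bar\nabla$ and $\bar\Delta$ act in $(x,t)$, and put $T=\bar\nabla\log m$. For the functions $g$ below, integration by parts gives

$$\int_0^\infty t\Big(\int\bar\Delta g\Big)dt=\int g\big|_{t=0}-\int g\big|_{t=\infty}.\tag{3.7}$$

Take $g=m^q$. Since $\bar\Delta m^q=q\beta m^q|T|^2$ and $m|_{t=\infty}=\bar m\le6$, the first claim follows.

Now fix $j$, and put

$$H=\sum_{Q\in\mathcal D_j}\nu_Q\log\nu_Q,\qquad\iota=\sum_{Q\in\mathcal D_j}\frac{|\bar\nabla\nu_Q|^2}{\nu_Q}.$$

The functions $F_Q$ and $m$ are harmonic, and $mH=\sum F_Q\log F_Q-m\log m$. Thus $\bar\Delta(mH)=m\iota$, that is, $\bar\Delta H+2T\cdot\bar\nabla H=\iota$. Consequently

$$\bar\Delta(m^qH)=m^q\big(\iota+2\beta\,T\cdot\bar\nabla H+q\beta|T|^2H\big).$$

We have $-C(1+j)\le H\le0$. By Cauchy–Schwarz,

$$|\bar\nabla H|^2\le\iota\sum_Q\nu_Q\log^2\nu_Q\le C(1+j)^2\iota.$$

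For the last inequality, treat the terms with $\nu_Q\ge(\#\mathcal D_j)^{-2}$ directly and use $\nu\log^2\nu\le C\sqrt\nu$ for the others. Therefore

$$\bar\Delta(m^qH)\ge\tfrac12m^q\iota-C\beta(1+j)^2m^q|T|^2.$$

By (3.7), $[I_j]\le C(1+j)^2(1+\beta\mathcal J)$. Multiply by $2^{-j\lambda/2}$ and sum over $j$. ∎

The derivative of the functional $J=\int m^{q-2}|\nabla m|^2$ in a direction $g$ is

$$\Phi(g)=\int W\big(2S\cdot\nabla g-\kappa|S|^2g\big).$$

**Lemma 6.** *We have $\mathcal J\le C+C\int_0^1t^3K\,dt$.*

*Proof.* Integration by parts gives $q\int m^q|S|^4=-\int m^q\operatorname{div}(|S|^2S)$. By Cauchy–Schwarz, $\int m^q|S|^4\le CK$. Since $-\partial_t^2m=m(\operatorname{div}S+|S|^2)$, we also get $\int m^{q-2}(\partial_t^2m)^2\le CK$.

Using $\partial_tm\le m/t$, we find

$$-P'=\kappa\int m^{q-3}(\partial_tm)^3-2\int m^{q-2}\,\partial_tm\,\partial_t^2m\le\frac Pt+C\sqrt{PK}.$$

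Multiplying by $t^2$ and integrating gives $2[P]\le[P]+C[P]^{1/2}[t^2K]^{1/2}$. So $[P]\le C[t^2K]$.

Next,

$$|J'|=|\Phi(\partial_tm)|=\Big|\int\partial_tm\,\big(2\operatorname{div}(WS)+\kappa W|S|^2\big)\Big|\le C\sqrt{PK}.$$

The same integration gives $[J]\le C[t^2K]$.

For $t\ge1$ we have $c\bar m\le m\le C\bar m$ and $|\nabla m|+|\nabla^2m|\le Ce^{-t}\bar m$. Hence $K\le Ce^{-t}$ there, which finishes the proof. ∎

### 3.3. The effect of one jump

Let $\varepsilon\le1/8$ be positive and small in terms of $n,d,\lambda$. Constants $C_\varepsilon$ may also depend on $\varepsilon$. For $0<t\le1$ and $0<|z|\le1$, put

$$r=\varepsilon t,\qquad w=\min(1,|z|^2/r^2),\qquad\hat z=z/\sqrt w,\qquad\rho=|\hat z|/r=\max(1,|z|/r).$$

**Lemma 7.** *With this notation,*

$$\Phi(D_z)\le-c\,\mathbf 1_{\{|z|\le r\}}\sum_i\int WF_i\,|(\nabla S)A_iz|^2+w\rho^\lambda\big(C(\varepsilon^3+\beta)J^*+C_\varepsilon I^*\big).$$

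*Proof.* Let $k\ge0$ be the least integer with $\sqrt{nd}\,2^{-k}|\hat z|\le\varepsilon^3t$. Then $2^k\le C\varepsilon^{-2}\rho$, so

$$\sum_{j\ge k}2^{k-j}I_j^*\le2^{k\lambda/2}I^*\le C_\varepsilon\rho^{\lambda/2}I^*.\tag{3.8}$$

For $|y|\le|\hat z|$, (3.4) and the convexity of the exponential function give

$$\frac{W(x+y)}{W(x)}\le(2\rho)^{(n+1)\beta}\le1+C\beta\rho^{\lambda/2}.\tag{3.9}$$

Split $D_z=w(D+E)$, where

$$D=\sum_{Q\in\mathcal D_k}\delta_{A_Q\hat z}F_Q .$$

Below, $\sum^\pm$ denotes the sum over $Q\in\mathcal D_k$ together with the average over the two choices $y=\pm A_Q\hat z$. We write $W'=W(\cdot+y)$ and $S'=S(\cdot+y)$.

*Step 1: the main term.* Put $V_Q=\nabla\log F_Q=S+\xi_Q$, and define

$$U=\sum\nolimits^\pm\int F_QW'|V_Q|^2,\qquad\Theta=\sum\nolimits^\pm\int F_QW'|\kappa S'-V_Q|^2.$$

Changing variables and completing the square gives

$$\kappa\,\Phi\big(F_Q(\cdot-y)\big)=\int F_QW'\big(|V_Q|^2-|\kappa S'-V_Q|^2\big).$$

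Since $\Phi(m)=(1+\beta)J$, we obtain

$$\kappa\,\Phi(D)=U-\Theta-(1-\beta^2)J.$$

By (3.5) and (3.9), $U\le(1+C\beta\rho^{\lambda/2})(J+I_k)$. Therefore

$$\Phi(D)\le-\Theta+C\rho^{\lambda/2}(\beta J+I_k).\tag{3.10}$$

We also record that

$$\sum\nolimits^\pm\int F_QW'|S'|^2\le C(\Theta+U)\le C\Theta+C\rho^{\lambda/2}(J+I_k).\tag{3.11}$$

*Step 2: the error.* Let $R^\uparrow$ denote the dyadic parent of a cube $R$. For large $j$, each cube of $\mathcal D_j$ contains a single $A_i$. Telescoping over the generations gives

$$wE=\sum_{Q\in\mathcal D_k}\big(\delta_{A_Qz}-w\,\delta_{A_Q\hat z}\big)F_Q+\sum_{j>k}\sum_{R\in\mathcal D_j}\big(\delta_{A_Rz}-\delta_{A_{R^\uparrow}z}\big)F_R .$$

Consider a cube $R\in\mathcal D_j$ contained in $Q\in\mathcal D_k$.

- If $|z|\ge r$, then $w=1$ and the first sum vanishes. The term for $R$ is at most $C2^{-j}|z|\sup|\nabla F_R|$ in absolute value. The supremum is over points within $\varepsilon^3t$ of $x\pm A_Q\hat z$.
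- If $|z|<r$, the quadratic Taylor terms in the first sum cancel, because $z\otimes z=w\,\hat z\otimes\hat z$. So the term for $Q$ is at most $Cwr^3\sup|\nabla^3F_Q|$. The term for $R$ is at most $C2^{-j}wr^2\sup|\nabla^2F_R|$. These suprema are over $B_r(x)$, which lies within $t/4$ of $x\pm A_Q\hat z$.

The same bounds hold for $\nabla E$ with one more derivative. Since $2^{-j}|\hat z|\le2^{k-j}\varepsilon^3t$, both cases give

$$t^{-1}|E|+|\nabla E|\le C\varepsilon^3\sum_{j\ge k}2^{k-j}\sum\nolimits^\pm\sum_{R\in\mathcal D_j,\,R\subset Q}G_R(\cdot-y).$$

Because $|S|\le C/t$, we have $|\Phi(E)|\le C\int W|S|\,(t^{-1}|E|+|\nabla E|)$. Change variables, and use

$$|S'|G_R\le F_R|S'|^2+G_R^2/F_R,\qquad \sum_{R\in\mathcal D_j,\,R\subset Q}F_R=F_Q.$$

Then (3.11), (3.9) and (3.6) yield

$$|\Phi(E)|\le C\varepsilon^3\Theta+C\varepsilon^3\rho^{\lambda/2}\sum_{j\ge k}2^{k-j}(J+I_j)^*.$$

Take $\varepsilon$ so small that $C\varepsilon^3\le\frac12$ here. With (3.10) and (3.8), we get

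$$w^{-1}\Phi(D_z)\le-\tfrac12\Theta+\rho^\lambda\big(C(\varepsilon^3+\beta)J^*+C_\varepsilon I^*\big).\tag{3.12}$$

This proves the lemma when $|z|>r$.

*Step 3: the gain from small jumps.* Suppose $|z|\le r$. Then $|\hat z|=r$, $\rho=1$ and $W'\ge cW$. By (3.4),

$$t|\nabla S|+t^2|\nabla^2S|\le C\,G(x)/m(x)\quad\text{on }B_r(x).$$

For $A_i\in Q$ we have $|(A_i-A_Q)\hat z|\le\varepsilon^3t$. Taylor's formula therefore gives

$$\kappa S'-V_Q=\pm\kappa(\nabla S)A_i\hat z-\beta S-\xi_Q+O(\varepsilon^2G/m).$$

Square this, multiply by $WF_i$, sum over $i$ and integrate. By (3.6),

$$\Theta\ge c\sum_i\int WF_i|(\nabla S)A_i\hat z|^2-C\big(\beta^2J+I_k+\varepsilon^4J^*\big).$$

Insert this in (3.12), and use (3.8) and $\sqrt w\,\hat z=z$. ∎

### 3.4. Proof of Proposition 4

Apply $\Phi$ to (3.3) at height $t\le1$. The left side gives

$$\Phi(\partial_sm)=\int\partial_s\big(m^{q-2}|\nabla m|^2\big)=0,$$

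by periodicity in $s$.

For the source term we have $W\le Ct^{-n\beta}$, $|S|\le C/t$ and $\int(|f|+t|\nabla f|)\le C$. Thus $|\Phi(f)|\le Ct^{-2-n\beta}$.

Now integrate Lemma 7 against $\pi$. By (2.2), $\int_{|z|\le1}w\rho^\lambda\,d\pi\le3h(r)$. Applying (3.2) to each row of $\nabla S$, we obtain

$$c\,r^2h(r)K\le h(r)\big(C(\varepsilon^3+\beta)J^*+C_\varepsilon I^*\big)+Ct^{-2-n\beta}.$$

By (2.1), $h(r)\ge t^{-2\lambda}$. Also $n\beta\le\lambda$. Hence

$$c\,\varepsilon^2t^2K\le C(\varepsilon^3+\beta)J^*+C_\varepsilon I^*+Ct^{\lambda-2}.$$

Multiply by $t$ and integrate over $(0,1)$. Lemmas 5 and 6 give

$$\mathcal J\le(C\varepsilon+C_\varepsilon\beta)\,\mathcal J+C_\varepsilon.$$

Choose first $\varepsilon$ and then $\beta$ so that $C\varepsilon+C_\varepsilon\beta\le\frac12$. Since $\mathcal J$ is finite, $\mathcal J\le C$. Lemma 5 then gives $\int m^q|_{t=0}\le C$. Letting $\eta$ run through an approximate identity completes the proof. ∎

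## 4. Proofs of Theorems 1 and 2

Let $p=q/(q-1)$.

### Proof of Theorem 2

Let $\Gamma$ be the law, under $ds\otimes\mathbb P$ with $s\in[0,1)$, of the triple consisting of $s$, $X_s$ mod $\mathbb Z^n$, and the point mass at $A_s$. By Itô's formula, the integral in (3.1) equals $\mathbb E[\phi(1,X_1)-\phi(0,X_0)]$. So (3.1) holds.

By Proposition 4, the periodization of the occupation measure of $(s,X_s)$ has a density of $L^q$ norm at most $C$. The same is then true of the occupation measure itself, since $\sum a_k^q\le(\sum a_k)^q$ for $a_k\ge0$. Hölder's inequality finishes the proof. ∎

### Proof of Theorem 1(a)

Fix $\tau>0$. The function $f\min(1,u^+/\tau)$, extended by zero outside $B_1$, is continuous. Let $g$ be the sum of its $\mathbb Z^n$-translates. Then $g\ge f$ on $\{u\ge\tau\}$, and

$$\|g\|_{L^p(\mathbb T^n)}\le C\|f\|_{L^p(B_1\cap\{u>0\})}.$$

For $\phi\in C^\infty(\mathbb T^n)$ and a probability measure $\Gamma$ on $\mathbb T^n\times\mathcal N$, consider

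$$\|\phi\|_\infty+\int(L_\nu\phi+g)\,d\Gamma.$$

This is convex and continuous in $\phi$. It is affine and weakly continuous in $\Gamma$, which ranges over a compact convex set.

Its infimum over $\phi$ is $-\infty$ unless $|\int L_\nu\phi\,d\Gamma|\le\|\phi\|_\infty$ for all $\phi$. In that case the infimum equals $\int g\,d\Gamma$, which is at most $C\|g\|_p$ by Proposition 4 applied to $ds\otimes\Gamma$. By the minimax theorem [Si], there is $\phi$ with

$$\|\phi\|_\infty+\max(\mathcal M^+\phi+g)\le a:=C\|g\|_p+\tau.$$

The maximum is nonnegative, as one sees at a minimum point of $\phi$. Thus $|\phi|\le a$ and $\mathcal M^+\phi\le a-g$.

Let $b=(9-|x|^2)^+$. For $x\in B_1$ we have $\delta_yb(x)=-|y|^2$ if $|y|\le2$, and $\delta_yb(x)\le0$ otherwise. So $\mathcal M^+b\le-\lambda$ in $B_1$, by (E). The function $\psi=\phi+a+2ab/\lambda$ therefore satisfies

$$0\le\psi\le Ca\ \text{ in }\mathbb R^n,\qquad\mathcal M^+\psi\le-g-a\ \text{ in }B_1.$$

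Suppose that $\sup(u-\psi)>\tau$. The supremum is then attained at some $x\in B_1$ with $u(x)>\tau$. At that point

$$-f(x)\le\mathcal M^+\psi(x)<-g(x)\le-f(x),$$

a contradiction. Hence $u\le\tau+Ca$. Let $\tau\to0$. ∎

### Proof of Theorem 1(b)

We first prove a growth lemma.

**Claim.** *There are $\delta_0\in(0,1)$ and $M>1$, depending only on $n,d,\lambda$, such that the following holds. If $u\ge0$, $\mathcal M^-u\le1$ in $B_1$, and $|\{u>M\}\cap B_{1/2}|>(1-\delta_0)|B_{1/2}|$, then $u\ge2$ in $B_{1/2}$.*

Take $\chi\in C_c^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$. The function $v=\chi-u/M$ satisfies $\mathcal M^+v\ge-C$ in $B_1$. It is nonpositive outside $B_{1/2}$, and $|\{v>0\}|\le\delta_0|B_{1/2}|$. By part (a), $v\le\frac12$ if $\delta_0$ is small. So $u\ge M/2$ on $\overline B_{1/4}$.

Next let $\psi=e^{-k|x|^2}-e^{-k}$ with $k=48/\lambda$. Then

$$e^{k|x|^2}\delta_y\psi(x)=e^{-k|y|^2}\cosh(2k\,x\cdot y)-1\ge2k^2(x\cdot y)^2e^{-k|y|^2}-\min(1,k|y|^2).$$

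Use (E) with $r=k^{-1/2}$. For $\frac14\le|x|\le1$ we get

$$\mathcal M^-\psi(x)\ge e^{-k|x|^2}h(r)\big(2e^{-1}k\lambda|x|^2-1\big)\ge e^{-k}.$$

The function $u-\frac M2\psi$ is nonnegative on $\overline B_{1/4}$ and outside $B_1$. If $M>2e^k$, it cannot have a negative minimum in between. Hence $u\ge\frac M2(e^{-k/4}-e^{-k})$ in $B_{1/2}$, and the claim follows for large $M$.

We now use the growing ink-spots lemma [IS, Lemma 2.1]:

> Let $E\subset F$ be open subsets of a ball $B_0$, with $|E|\le(1-\delta_0)|B_0|$. Suppose that every ball $B\subset B_0$ with $|B\cap E|>(1-\delta_0)|B|$ lies in $F$. Then $|E|\le(1-c_n\delta_0)|F|$.

By homogeneity we may assume that $\inf_{B_{1/2}}u\le1$ and $C_0\le1$. Put $E_j=\{u>M^j\}\cap B_{1/2}$. The claim gives $|E_1|\le(1-\delta_0)|B_{1/2}|$.

If $B_\rho(x)\subset B_{1/2}$, then $B_{2\rho}(x)\subset B_1$ and $h(2\rho)\ge1$. So the rescaled claim applies to $u/M^j$ in $B_{2\rho}(x)$. The ink-spots lemma yields $|E_{j+1}|\le(1-c_n\delta_0)|E_j|$, which proves (b). ∎

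### Proof of Theorem 1(c)

Assume $|u|\le\frac12$ and $C_0\le1$. We show by induction that

$$\operatorname*{osc}_{B_{\theta^j}}u\le\theta^{j\alpha}\qquad(j\ge0)$$

for suitable $\theta\le\frac14$ and $\alpha\le\lambda$ with $\theta^\alpha\ge\frac12$. Applying this, after rescaling, in the balls $B_{1/2}(x)$ with $x\in B_{1/2}$ gives (c).

Suppose that the bound holds up to $j$. Put $\rho=\theta^j$ and $r=2\theta\rho$. If $\operatorname{osc}_{B_\rho}u\le\rho^\alpha/2$, there is nothing to prove. Otherwise one of the functions

$$\rho^{-\alpha}\big(u-\inf_{B_\rho}u\big),\qquad\rho^{-\alpha}\big(\sup_{B_\rho}u-u\big)$$

exceeds $\frac14$ on at least half of $B_{r/2}$. Call it $v$. Then $v\ge0$ in $B_\rho$, and the induction hypothesis gives $v^-(x)\le2\rho^{-\alpha}\min(1,|x|)^\alpha$.

If $x\in B_r$ and $|x\pm Az|\ge\rho$, then $|z|>\rho/2$ and $|x\pm Az|\le2|z|$. By (2.2), $\mathcal M^+v^-\le4h(\rho/2)$ in $B_r$. By (2.1), $\rho^{-\alpha}\le h(\rho/2)$. Since $v^-$ vanishes in $B_\rho$, it may be subtracted from test functions, and we obtain

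$$\mathcal M^-v^+\le5h(\rho/2)\le5(4\theta)^{2\lambda}h(r)\quad\text{in }B_r.$$

Part (b) gives

$$\inf_{B_{r/2}}v+5(4\theta)^{2\lambda}\ge2c_1,$$

with $c_1=c_1(n,d,\lambda)>0$. Choose $\theta$ so that $5(4\theta)^{2\lambda}\le c_1$. Then $\operatorname{osc}_{B_{\theta\rho}}u\le(1-c_1)\rho^\alpha$. The induction closes if $\alpha$ is so small that $\theta^\alpha\ge\max(\frac12,1-c_1)$. ∎

## 5. Proof of Theorem 3

The notation here is independent of Sections 2–4.

It suffices to treat $n=1$. For $n>1$, place a copy of $\mu$ on each coordinate axis, set $a_N=1$ off the first axis, and let all functions depend only on $x_1$.

### 5.1. The reference measure

Let $M\ge16$ be a power of 2, to be chosen large depending only on $\sigma$. For $i\in\mathbb Z$, put

$$Y_i=\{lM^{-i-1}:l=1,\dots,M-1\}.$$

Let $\mu$ give mass $M^{i\sigma}/(2M-2)$ to each point of $\pm Y_i$. Its operator is

$$L_0f=\sum_{i\in\mathbb Z}\frac{M^{i\sigma}}{M-1}\sum_{y\in Y_i}\delta_yf.$$

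Consecutive positive atoms have ratio at most 2. So each interval $[r,2r)$ contains at least one and at most $2M$ atoms, each of mass comparable to $r^{-\sigma}$. Thus $\mu$ satisfies (1.2), and the symbol of $-L_0$ is comparable to $|\xi|^\sigma$.

### 5.2. Two phases

Consider the disjoint subsets of $\mathbb T$

$$U_+=(0,\tfrac14)\cup(\tfrac38,\tfrac58),\qquad U_-=(\tfrac14,\tfrac38)\cup(\tfrac58,1).$$

Each has measure $\frac12$. Let $U$ be either of them.

For every $\xi\in\mathbb T$, the set $U$ meets its reflection $2\xi-U$. Otherwise the reflection would agree almost everywhere with the other set, whose arcs have different lengths. Since $U$ is open, there is a dyadic rational $y\in(0,1)$ with both $\xi+y$ and $\xi-y$ in $U$.

By compactness, there are finitely many dyadic rationals $y_l\in(0,1)$, a smooth partition of unity $(\zeta_l)$ on $\mathbb T$, and $\psi\in C_c^\infty(U)$ with $0\le\psi\le1$, such that

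$$\psi(\xi+y_l)=\psi(\xi-y_l)=1\qquad\text{for }\xi\in\operatorname{supp}\zeta_l.\tag{5.1}$$

These choices do not depend on $M$. Take $M$ so large that all $My_l$ are integers. Then $M^{-i}y_l\in Y_i$. Put

$$\theta=M^{-15},\qquad\mathcal I=\{N+1,\dots,2N\},\qquad b_i(x)=\theta^{3\psi(M^ix)},\qquad b_S=\prod_{i\in S}b_i,$$

and define

$$Tf(x)=\theta^{-3}\sum_{i\in\mathcal I}M^{i\sigma}b_i(x)\sum_l\zeta_l(M^ix)\,\delta_{M^{-i}y_l}f(x).$$

Informally, whenever $M^ix$ leaves $U$, the operator $T$ sends it back at a high rate by a symmetric jump.

The range of $L_0+T$ on $C^\infty(\mathbb T)$ contains no strictly positive function, by the maximum principle. By the Hahn–Banach theorem, there is a probability measure $\gamma$ on $\mathbb T$ with

$$\int(L_0+T)f\,d\gamma=0\qquad\text{for all }f\in C^\infty(\mathbb T).\tag{5.2}$$

**Lemma 8.** *If $M$ is large, depending only on $\sigma$, then $p(S):=\int b_S\,d\gamma\le\theta^{|S|}$ for all $N$ and all $S\subset\mathcal I$.*

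*Proof.* Since $p(\emptyset)=1$, it suffices to show that no nonempty $S$ maximizes $\theta^{-|S|}p(S)$. Suppose that one does. Put $p=p(S)>0$ and $j=\max S$. By maximality,

$$p(S\cup\{i\})\le\theta p\quad(i\in\mathcal I\setminus S),\qquad p(S\setminus\{i\})\le p/\theta\quad(i\in S).\tag{5.3}$$

Let $i\in\mathbb Z$ and $y\in Y_i$. Translation by $\pm y$ does not change $b_k$ for $k>i$. The product $B=\prod_{k\in S,\,k<i}b_k$ satisfies

$$|(\log B)^{(l)}|\le C(\log M)\,M^{l\min(i-1,j)}\qquad(l=1,2),$$

with an absolute constant $C$. Since $|y|\le M^{-i}$, for large $M$ we obtain

$$B(x\pm y)\le2B(x),\qquad|\delta_yB|\le e_iB,\qquad e_i:=C(\log M)^2M^{-2\max(1,i-j)}.$$

Consequently

$$\delta_yb_S\le e_i\,b_S\qquad\text{if }i\notin S,\tag{5.4}$$

$$\delta_yb_S\le\big(b_i(\cdot+y)+b_i(\cdot-y)\big)\,b_{S\setminus\{i\}}-b_S\qquad\text{if }i\in S.\tag{5.5}$$

Because $0<\sigma<2$, for large $M$ we also have

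$$\sum_{i\le j}M^{i\sigma}\le2M^{j\sigma},\qquad\sum_{i\in\mathbb Z}M^{i\sigma}e_i\le C(\log M)^2M^{\sigma-2}M^{j\sigma}\le\tfrac12M^{j\sigma}.$$

Using $b_i\le1$ and (5.3)–(5.5), we get

$$\int L_0b_S\,d\gamma\le M^{j\sigma}p\,\big(\tfrac12+4\theta^{-1}\big).$$

Now consider $\int Tb_S\,d\gamma$. By (5.3) and (5.4), the levels $i\notin S$ contribute at most $\frac12\theta^{-2}M^{j\sigma}p$.

For $i\in S$, both landing points of a jump of $T$ have $b_i=\theta^3$, by (5.1). By (5.5), the $i$-th term of $Tb_S$ is therefore at most $M^{i\sigma}(2b_S-\theta^{-3}b_ib_S)$. We keep the negative part only for $i=j$. By Cauchy–Schwarz and (5.3),

$$\int b_jb_S\,d\gamma\ge\frac{p^2}{p(S\setminus\{j\})}\ge\theta p.$$

Hence

$$\int Tb_S\,d\gamma\le M^{j\sigma}p\,\big(4-\tfrac12\theta^{-2}\big).$$

Now (5.2) gives $0\le\frac92+4\theta^{-1}-\frac12\theta^{-2}$. This is false for $\theta=M^{-15}$. ∎

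### 5.3. Joining the phases

Fix $M$ so that Lemma 8 holds for both $U_+$ and $U_-$. Denote the corresponding objects by $\psi_\pm$, $T_\pm$ and $\gamma_\pm$.

Choose a smooth $\omega:\mathbb T\to[0,1]$ that equals 0 on $\operatorname{supp}\psi_+$ and 1 on $\operatorname{supp}\psi_-$. Set

$$\Omega(x)=\frac1N\sum_{i\in\mathcal I}\omega(M^ix).$$

If $\Omega(x)>\frac13$, then $\psi_+(M^ix)=0$ for more than $N/3$ indices $i$. In the $+$ phase, this means that $b_S(x)=1$ for some $S$ with $|S|>N/3$. The same holds in the $-$ phase if $\Omega(x)<\frac23$. Lemma 8 and a union bound give

$$\gamma_+(\Omega>\tfrac13)\le2^NM^{-5N},\qquad\gamma_-(\Omega<\tfrac23)\le2^NM^{-5N}.\tag{5.6}$$

Let $\chi$ be a smooth function of $\Omega$ with values in $[0,1]$, equal to 1 where $\Omega\le\frac13$ and to 0 where $\Omega\ge\frac23$. Define

$$L=L_0+\chi T_++(1-\chi)T_-.$$

Then $Lf(x)=\int\delta_yf(x)\,a(x,y)\,\mu(dy)$, where $a$ is even in $y$, and smooth and $M^{-N}$-periodic in $x$. Moreover $1\le a\le1+M\theta^{-3}$, and this bound does not depend on $N$.

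We solve

$$v-Lv=2\chi-1\quad\text{on }\mathbb T.\tag{5.7}$$

The operator $1-L_0$ is an isomorphism $H^{s+\sigma}(\mathbb T)\to H^s(\mathbb T)$ for every $s$. The operator $L-L_0$ is a finite sum of translations with smooth coefficients, so it is bounded on every $H^s$. Thus $1-L:H^\sigma\to L^2$ is Fredholm of index zero, and solutions with smooth data are smooth. The maximum principle gives injectivity.

So (5.7) has a unique smooth solution. By the maximum principle $|v|\le1$, and hence $|Lv|\le2$. By uniqueness, $v$ is $M^{-N}$-periodic.

We have $|T_\pm v|\le4\theta^{-3}M^{4N}$ and

$$Lv=(L_0+T_+)v+(1-\chi)(T_--T_+)v.$$

Integrate (5.7) against $\gamma_+$. By (5.2) and (5.6),

$$\Big|\int v\,d\gamma_+-1\Big|\le\big(2+8\theta^{-3}M^{4N}\big)2^NM^{-5N}\longrightarrow0\qquad(N\to\infty).$$

In the same way, $\int v\,d\gamma_-\to-1$. By periodicity, the oscillation of $v$ on $(-M^{-N},M^{-N})$ tends to 2.

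### 5.4. Removing the right-hand side

Choose $u_N\in C_c^\infty(\mathbb R)$ with $|u_N|\le2$ and

$$u_N=v\ \text{ for }|x|\le2,\qquad u_N=2\ \text{ for }4\le|x|\le6,\qquad u_N=-2\ \text{ for }9\le|x|\le11.$$

On $[-1,1]$, only jumps of length greater than 1 contribute to $L(u_N-v)$. So $|Lu_N|\le C_1$ there, with $C_1$ independent of $N$. On the same interval,

$$\delta_5u_N=2-v\in[1,3],\qquad\delta_{10}u_N=-(2+v)\in[-3,-1].$$

The function

$$c=\frac{Lu_N+C_1(2-v)}{2+v}$$

is smooth on $[-1,1]$ and takes values in $[0,4C_1]$. By construction,

$$Lu_N+C_1\,\delta_5u_N+c\,\delta_{10}u_N=0\quad\text{in }(-1,1).$$

Since $5,10\in Y_{-1}$, this is an equation of the required form, with coefficient bounds independent of $N$. Taking $r_N=M^{-N}$ completes the proof. ∎
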